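# The Broué–Malle–Rouquier freeness conjecture via straight segments

Claude

*Autonomous unpublished manuscript*

**Abstract.** Broué, Malle and Rouquier conjectured that the generic Hecke algebra of a complex reflection group $W$ is free of rank $|W|$. The known proofs go through the Shephard–Todd classification and depend on long calculations, by hand or by computer. We give a short proof that applies to all $W$ at once: the straight segments joining a generic point to the points of a regular orbit form a basis. The argument combines one wall-crossing relation with the triangle inequality. For the tetrahedral and octahedral families we also recover bases of the shape found by Chavli.

**Keywords:** Hecke algebras, BMR freeness conjecture, complex reflection groups, braid groups.

## Introduction

The Iwahori–Hecke algebra of a finite Coxeter group has a basis built from reduced words. Broué, Malle and Rouquier [BMR] attached to every complex reflection group $W$ a generic Hecke algebra $H$, defined over a ring $R$ of Laurent polynomials with integer coefficients. No comparable theory of reduced words is available in this generality, and they left it as a conjecture that $H$ is a free $R$-module of rank $|W|$.

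The conjecture was settled by working through the Shephard–Todd list. The infinite series is treated in [AK, A, BM], the group $G_4$ in [BM, F, M1], and the non-real exceptional groups of rank at least 3, together with $G_{12}$ and $G_{22}$, in [M1, M2, MP]. Chavli [C] proved it for the tetrahedral and octahedral families $G_4,\dots,G_{15}$ and for $G_{16}$, with a separate calculation for each new group. Marin [M3] and Tsuchioka [T] dealt with the last five groups.

Tsuchioka's computer method covers all the exceptional groups of rank 2, and a recent computer verification [CCPP] covers all the exceptional groups. Etingof [E] gave a more conceptual argument in characteristic zero. It combines a theorem of Losev [Lo] with the finiteness theorem of Etingof and Rains [ER] in rank 2, and with the case-by-case results in higher rank.

We prove the conjecture over $R$ for every $W$, without using the classification, a presentation of the braid group, or a computer. To our knowledge this is the first such proof. As in the earlier work, the task is to find $|W|$ elements that span $H$.

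Section 1 contains the definitions, and Section 2 contains the whole proof of the conjecture. We join a moving point $y$ to each point $a$ of a regular orbit by a segment. When $[y,a]$ passes through a reflecting hyperplane, the Hecke relation produces correction terms, in which the segment is bent at the hyperplane. A bent segment ends at a point strictly closer to $y$ than $a$ is. An induction on the number of closer points then shows that the span of the segments never changes, and hence is all of $H$.

Chavli's main theorem also says that, for her two families, a basis can be formed from the powers of a central braid and lifts of the elements of $W/Z(W)$. Section 3 recovers this refinement for all twelve groups from one short calculation. It is not needed for freeness.

Several ideas have antecedents. In the real case, the geometric description of the standard basis goes back to Deligne [D]. Segments folded along reflecting hyperplanes appear in Littelmann's path model and in the Hecke paths of Kapovich and Millson [KM]. Honda, Krutowski, Tian and Yuan [HKTY1, HKTY2] relate Hecke algebras, with formal parameters, to Morse theory on path spaces and to Floer theory. Our filtration by distance is analogous to a Stokes filtration. We use no result from these works.

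## 1. The BMR freeness conjecture

### 1.1 Complex reflection groups and their braid groups

Let $V$ be a finite-dimensional complex vector space, and let $W\subset GL(V)$ be a finite group generated by pseudo-reflections. Fix a $W$-invariant Hermitian norm $|\cdot|$. Let $\mathcal A$ be the set of reflecting hyperplanes, and for $L\in\mathcal A$ let $\alpha_L$ be a linear form with kernel $L$. The pointwise stabilizer of $L$ is cyclic, say of order $e_L$. It has a generator $s_L$ with $\alpha_L\circ s_L=\exp(2\pi i/e_L)\,\alpha_L$.

The group $W$ acts freely on $X=V\setminus\bigcup\mathcal A$ by Steinberg's theorem [S]. Fix $x\in X$ and put $O=Wx$, so that $|O|=|W|$. We write $\gamma*\delta$ for the path $\gamma$ followed by $\delta$, and $[y,a]$ for the segment from $y$ to $a$.

The *braid group* $B=\pi_1(X/W)$ consists of the homotopy classes of paths in $X$ from $x$ to a point of $O$. If $\beta$ ends at $wx$, its image in $W$ is $w$, and $\beta\beta'=\beta*w(\beta')$.

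Take a ball centred at a point of $L$ and meeting no other member of $\mathcal A$, and a point $q\notin L$ in this ball. Let $\rho_j$ be the arc from $q$ to $s_L^jq$ that rotates the component of $q$ orthogonal to $L$ through the angle $2\pi j/e_L$. For any path $\gamma$ in $X$ from $x$ to $q$, the braid
$$\sigma=\gamma*\rho_1*s_L(\gamma^{-1})$$
is called a *distinguished braided reflection* around $L$. For any path $\delta$ in $X$ from $q$ to a point of $O$, the definition of the product gives
$$\gamma*\rho_j*s_L^j(\delta)=\sigma^j\cdot(\gamma*\delta)\quad\text{in }B. \tag{1}$$

### 1.2 Generic Hecke algebras

Let $R=\mathbb Z[u_{L,i}^{\pm1}]$, where $1\le i\le e_L$ and $u_{L,i}$ depends only on $i$ and the $W$-orbit of $L$.

**Definition 1.1.** The *generic Hecke algebra* $H$ is the quotient of $RB$ by the relations $\prod_{i=1}^{e_L}(\sigma-u_{L,i})=0$, for all $L\in\mathcal A$ and all distinguished braided reflections $\sigma$ around $L$.

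We use the same symbol for a braid and its image in $H$. Expanding the relation gives
$$\sigma^{e_L}\in R^\times+R\sigma+\dots+R\sigma^{e_L-1}. \tag{2}$$

The following standard reduction was published together with the conjecture. Its proof is a short monodromy argument that does not distinguish cases.

**Proposition 1.2** ([BMR, proof of Theorem 4.24]; see [M2, Proposition 2.4(1)]). *If $|W|$ elements span $H$ over $R$, then they form an $R$-basis of $H$.*

## 2. The freeness conjecture for an arbitrary complex reflection group

### 2.1 Finding the basis

Let $\tilde X$ be the universal cover of $X$. A point $\tilde y\in\tilde X$ over $y\in X$ is a homotopy class of paths from $x$ to $y$. For $a\in O$ with $[y,a]\subset X$, put
$$T_a(\tilde y)=\tilde y*[y,a]\in B.$$
The function $T_a$ is defined on an open subset of $\tilde X$ and is locally constant there.

A *wall* is a real hyperplane of $V$ of the form $L+\mathbb Ra$, with $L\in\mathcal A$ and $a\in O$. There are finitely many walls, and each contains exactly one complex hyperplane. If $[y,a]$ meets $L$, then $y$ lies on the wall $L+\mathbb Ra$.

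We call $y$, and any $\tilde y$ over it, *generic* if $y$ lies on no wall. Generic points are dense, and all the $T_a$ are defined at them. For $J\subset O$ and generic $\tilde y$, set
$$U_J(\tilde y)=\sum_{a\in J}R\,T_a(\tilde y)\subset H.$$
We shall show that $H=U_O(\tilde y)$.

### 2.2 Crossing a wall

Suppose that $\tilde y\in\tilde X$ lies over a point $y$ on exactly one wall, and that $[y,a]$ meets $L\in\mathcal A$ at a point $p$, where $a\in O$. The wall is then $L+\mathbb Ra$, so $[y,a]$ meets no other member of $\mathcal A$. Write $s=s_L$ and $e=e_L$, and put
$$y_r=(1-r)y+rp,\qquad \tilde y_r=\tilde y*[y,y_r]\qquad(0\le r<1).$$

**Lemma 2.1.** *Let $r$ be close enough to $1$, and let $\tilde y^+,\tilde y^-$ be generic points close enough to $\tilde y$, on opposite sides of the wall. Then $[y_r,s^ja]\subset X$ for $0<j<e$, and*
$$T_a(\tilde y^+)\in R\,T_a(\tilde y^-)+\sum_{0<j<e}R\,T_{s^ja}(\tilde y_r).$$

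*Proof.* The segments $[p,s^ja]=s^j[p,a]$ meet no member of $\mathcal A$ other than $L$. The same is therefore true of a small $\varepsilon$-neighbourhood $N$ of $[y,p]\cup\bigcup_j[p,s^ja]$.

The set $N$ is star-shaped about $p$. Homotheties centred at $p$ preserve $\arg\alpha_L$ and shrink any loop in $N\setminus L$ into a small ball about $p$. Hence a path in $N\setminus L$ is determined up to homotopy by its endpoints and the variation of $\arg\alpha_L$ along it.

Normalize $\alpha_L(a)=1$. Then the wall is $\{\alpha_L\in\mathbb R\}$, each $\alpha_L(y_r)$ is a negative real number, and $\alpha_L(s^ja)=\exp(2\pi ij/e)$. For $0<j<e$ let
$$\omega_j=[y,y_r]*[y_r,s^ja].$$
Let $\omega_0$ and $\omega_e$ be the two paths $[y,y^\pm]*[y^\pm,a]$, labelled so that $\operatorname{Im}\alpha_L\ge0$ along $\omega_0$. For every $0\le j\le e$, the path $\omega_j$ runs in $N\setminus L$ from $y$ to $s^ja$, and $\arg\alpha_L$ varies along it by $2\pi j/e-\pi$.

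Choose $q\in(p,a]$ near $p$. Comparing variations, we see that $\omega_j$ is homotopic to $\omega_0*[a,q]*\rho_j*s^j[q,a]$. By (1), there is a distinguished braided reflection $\sigma$ around $L$ such that
$$\tilde y*\omega_j=\sigma^j\cdot(\tilde y*\omega_0)\qquad(0\le j\le e).$$
The two extreme terms are the $T_a(\tilde y^\pm)$, and the others are the $T_{s^ja}(\tilde y_r)$. By (2), either extreme term is an $R$-linear combination of the remaining $e$ terms. ∎

### 2.3 The induction

For $J\subset O$ consider the open set
$$\Omega_J=\{y\in X:\ |y-a|<|y-b|\ \text{ for all }a\in J,\ b\in O\setminus J\},$$
and let $\tilde\Omega_J$ be its preimage in $\tilde X$. Note that $\Omega_O=X$.

**Proposition 2.2.** *For every $J\subset O$, the function $U_J$ on the generic points of $\tilde\Omega_J$ extends to a locally constant function on $\tilde\Omega_J$.*

The extension is unique by density, and we denote it by $U_J$ again. Passing to a nearby generic point shows that, wherever the terms are defined,
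$$U_{J'}(\tilde y)\subset U_J(\tilde y)\ \text{ if }J'\subset J,\qquad T_a(\tilde y)\in U_J(\tilde y)\ \text{ if }a\in J.$$

*Proof.* We argue by induction on $|J|$, the case $J=\emptyset$ being trivial.

Two generic points of a ball contained in $\Omega_J$ can be joined inside that ball by a path that crosses the walls one at a time. So let $\tilde y\in\tilde\Omega_J$ lie over exactly one wall, and let $\tilde y^\pm$ be nearby generic points on its two sides. By symmetry it suffices to prove that
$$T_a(\tilde y^+)\in U_J(\tilde y^-)\qquad\text{for all }a\in J.$$
If $[y,a]\subset X$, then $T_a(\tilde y^+)=T_a(\tilde y^-)$. Otherwise we are in the situation of Lemma 2.1, whose notation we keep. It remains to show that $T_{s^ja}(\tilde y_r)\in U_J(\tilde y^-)$ for $0<j<e$ and $r$ near $1$.

For $0\le r<1$ put
$$J_r=\{b\in O:\ |y_r-b|<|y_r-a|\}.$$
Then $y_r\in\Omega_{J_r}$. Since $y_r$ moves straight towards $a$, the triangle inequality shows that $|y_r-b|-|y_r-a|$ is non-decreasing in $r$. Thus $J_r$ can only shrink as $r$ grows. Also $J_0\subset J\setminus\{a\}$, because $y\in\Omega_J$. The induction hypothesis therefore applies to every $J_r$, and we may define
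$$M_r=U_{J_r}(\tilde y_r).$$

The interval $[0,1)$ is a finite union of intervals $[c,c')$ on which $J_r$ is constant. By the induction hypothesis, $M_r$ is constant on each of them. If $c>0$ and $r<c$ is close to $c$, then $y_r\in\Omega_{J_c}$, and
$$M_c=U_{J_c}(\tilde y_r)\subset U_{J_r}(\tilde y_r)=M_r.$$
So $M_r$ too can only shrink as $r$ grows. Consequently, for all $r$,
$$M_r\subset M_0=U_{J_0}(\tilde y^-)\subset U_J(\tilde y^-).$$

Finally, let $0<j<e$ and let $r$ be near $1$. The segment $[y_r,s^ja]$ lies in $X$, so it does not contain $p$. As $s$ is an isometry fixing $p$,
$$|y_r-s^ja|<|y_r-p|+|p-s^ja|=|y_r-p|+|p-a|=|y_r-a|.$$
Hence $s^ja\in J_r$, and $T_{s^ja}(\tilde y_r)\in M_r\subset U_J(\tilde y^-)$. ∎

**Theorem 2.3.** *For every generic $\tilde y$ we have $H=U_O(\tilde y)$.*

*Proof.* The space $\tilde\Omega_O=\tilde X$ is connected, so by Proposition 2.2 the function $U_O$ takes a single value $U$. A braid $\beta\in B$ is a point of $\tilde X$ over some $a\in O$, and $\beta=T_a(\beta)\in U$. The braids span $H$, so $H=U$. ∎

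**Corollary 2.4.** *For every complex reflection group $W$, the algebra $H$ is a free $R$-module of rank $|W|$. For every generic $\tilde y$, the braids $T_a(\tilde y)$, $a\in O$, form a basis.*

*Proof.* Combine Theorem 2.3 with Proposition 1.2. ∎

**Remark 2.5.** For small $\theta>0$ the point $y=\exp(i\theta)x$ is generic, since no ratio $\alpha_L(y)/\alpha_L(a)$ is real. This gives the basis
$$T_w=[x,y]*[y,wx]\qquad(w\in W),$$
in which $T_w$ lifts $w$ and $T_1=1$. If $W$ is a Coxeter group and $x$ lies in a real chamber, it is the usual basis of the Iwahori–Hecke algebra.

## 3. Bases for the tetrahedral and octahedral families

For irreducible $W$, let $z_W\in B$ be the central braid $\theta\mapsto\exp(2\pi i\theta/|Z(W)|)\,x$, $0\le\theta\le1$. For $G_4,\dots,G_{15}$ we now construct bases of the form $(z_W^kv_c)$. We use two standard facts.

- Each of these groups is a subgroup of $W_0=G_{11}$, which has order $576$ and a centre of order $24$ [LT, Chapter 6].
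- The braid group $B_0$ of $W_0$ is generated by distinguished braided reflections $s,t,u$, whose images in $W_0$ have orders $2,3,4$ and whose product $stu$ equals $z:=z_{W_0}$ [BMR, tables].

The candidate basis for $G_{11}$ and the basic move (3) below are Chavli's [C], who builds on [ER]. The idea of descending from a maximal group to its subgroups is due to Malle [Ma].

### 3.1 The case of $G_{11}$

We phrase the calculation without coefficients, so that it serves for all twelve groups.

Call $K\subset B_0$ *closed* if the following holds for all $g,g'\in B_0$ and $(\sigma,e)\in\{(s,2),(t,3),(u,4)\}$: whenever $K$ contains $g\sigma^jg'$ for $e$ consecutive integers $j$, it contains $g\sigma^jg'$ for all $j$.

Write $K'\prec K$ if $K'$ lies in the closure of $K$, that is, in the smallest closed set containing $K$. Write $g\equiv g'\bmod K$ if $K\cup\{g\}$ and $K\cup\{g'\}$ have the same closure. Both relations are preserved by left and right translation.

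Put $K_{[i,j]}=\bigcup_{k=i}^jz^kK$. Let $A=\langle u\rangle$ and $C=\langle t\rangle$ be the cyclic subgroups of $B_0$ generated by $u$ and $t$, and set
$$E=AC\cup Atu^{-1}C,\qquad D=ACA,\qquad P=ACAC,\qquad Q=ACACAC,\qquad h=tu^{-1}t.$$

Since $tu=zs^{-1}$ and $z^2u^{-1}t^{-1}=zs$, we have the first congruence below. The second is its conjugate by $u$:
$$tu\equiv z^2u^{-1}t^{-1},\qquad ut\equiv z^2t^{-1}u^{-1}\qquad\bmod\{z\}. \tag{3}$$
Changing an exponent of $t$ and then using (3), we get
$$z^2tu^{-1}\equiv z^2t^{-2}u^{-1}\equiv t^{-1}ut\qquad\bmod (AC)_{[0,2]}. \tag{4}$$

**Lemma 3.1.**

1. *For $-2\le j\le0$ we have $Cu^j\prec E_{[-2,0]}\cup\{tu^{-2}\}$. Moreover $P\prec E_{[-2,2]}\cup Atu^{-2}C$ and $P\prec E_{[-2,4]}$.*
2. *$z^2h\equiv h^{-1}\bmod D_{[0,2]}$, and $z^6h\equiv uhu\bmod D_{[0,6]}$.*
3. *$hu\equiv z^2tu^{-2}t^{-1}\bmod\{ztu^{-1}\}$. Moreover $hu\prec P_{[1,2]}$ and $hu^{-1}\prec P_{[-4,0]}$.*
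4. *The closure of $P_{[0,17]}$ contains $(AhAC)_{[0,17]}$, $Q_{[4,13]}$ and $z^{18}tu^{-2}$.*

*Proof.* 1. By (3) and (4),
$$t^{-1}u^{-1},\ t^{-1}u^{-2}\prec E_{[-2,-1]},\qquad tu,\ t^{-1}u\prec E_{[0,2]},\qquad tu^2\prec\{zu,\ z^2u^{-1}t^{-1}u\}\prec E_{[1,4]}.$$
The claims follow, since it is enough to consider $t^iu^j$ with $|i|\le1$ and, for each $i$, four consecutive values of $j$.

2. By (3), $t^{-1}ut\prec D_{[1,2]}$. So (4) gives $z^2h\equiv t^{-1}ut^2\equiv t^{-1}ut^{-1}=h^{-1}$ modulo $D_{[0,2]}$. Next, (3) gives $tut^{-1}\prec D_{[1,2]}$ and $tu^{-1}t^{-1}\prec D_{[-2,-1]}$. Hence, modulo $D_{[0,4]}$,
$$z^4h^{-1}=z^4u(u^{-1}t^{-1})ut^{-1}\equiv z^2utu^2t^{-1}\equiv z^2utu^{-2}t^{-1}\equiv utu^{-1}tu=uhu.$$

3. The first two claims follow from (3). The last follows from part 2, because (3) gives $z^{-2}h^{-1}u^{-1}=z^{-2}t^{-1}u(t^{-1}u^{-1})\prec P_{[-4,-3]}$.

4. Let $Y$ be the closure of $P_{[0,17]}$, so that $AYC=Y$. Let $0\le k\le17$. By part 2, whether $z^khu^l$ lies in $Y$ depends only on $k+6l$. By part 3 it lies in $Y$ if $l=1$ and $k\le15$, and also if $l=-1$ and $k\ge4$. It therefore lies in $Y$ whenever $-2\le k+6l\le21$. For each $k$ this covers four consecutive values of $l$, and hence all $l$. Thus $(AhAC)_{[0,17]}\subset Y$.

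In particular $z^{16}hu\in Y$, so $z^{18}tu^{-2}\in Y$ by part 3.

Finally, $tu^{-1}C\prec\{tu^{-1}t^{-1},tu^{-1},h\}$ shows that $E\prec D_{[-2,0]}\cup Ah$. By part 1, $Q=PAC\prec(P\cup AhAC)_{[-4,4]}$. Hence $Q_{[4,13]}\subset Y$. ∎

**Proposition 3.2.** *We have $B_0\prec\bigcup_{k\in\mathbb Z}z^kE$ and $z^{24}E\prec E_{[0,23]}$.*

*Proof.* The group $B_0$ is generated by $z,t,u$, and Lemma 3.1 gives $PAC\prec\bigcup_kz^kP\prec\bigcup_kz^kE$. The first claim follows by induction on the number of factors $AC$.

Let $K$ be the closure of $E_{[0,23]}$, so that $AKC=K$. By Lemma 3.1(1), $P_{[2,19]}\subset K$. Take $n=20,21,22$ in turn. Lemma 3.1(4) gives $z^ntu^{-2}\prec P_{[n-18,n-1]}\subset K$, and for $n\le21$ Lemma 3.1(1) then gives $z^nP\subset K$. Using these two parts of the lemma once more, we find that $K$ contains
$$P_{[2,21]},\qquad (AhAC)_{[2,21]},\qquad Q_{[6,17]},\qquad z^{22}Cu^j\quad(-2\le j\le0). \tag{5}$$

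Put $g_l=z^{12}hu^lt^{-1}u$. By Lemma 3.1(3) and (3),
$$g_{-1},\ g_0,\ g_1\prec Q_{[8,14]},\qquad g_{-2}\prec\{z^{11}h,\ z^{10}hu^{-1}tu^2\}\prec Q_{[6,11]}.$$
Hence $g_2\in K$. By Lemma 3.1(2) and (3), modulo $Q_{[13,17]}$,
$$g_2\equiv z^{14}tu^{-2}h^{-1}u\equiv z^{16}tu^{-2}hu\equiv z^{18}tu^{-2}tu^{-2}t^{-1}.$$
So $z^{18}tu^jtu^{-2}\in K$ for $j=-2$. By (5) and (3) the same holds for $j=-1,0,1$, and therefore for $j=2$. Applying (3) twice gives
$$z^{18}(tu)(ut)u^{-2}\equiv z^{22}u^{-1}t^{-2}u^{-3}\qquad\bmod P_{[19,21]}.$$
Together with (5), this shows that $z^{22}t^{-2}u^j\in K$ for $-3\le j\le0$, and hence for $j=1$.

We also have $z^{22}t^{-1}u\prec\{z^{21}u^2,\ z^{20}utu^2\}\subset K$ and $z^{22}u\in K$. Thus $z^{22}Cu\subset K$. Now (3) gives $z^{24}AC\subset K$, and (4) gives $z^{24}tu^{-1}\in K$. ∎

### 3.2 The groups $G_4,\dots,G_{15}$

Let $\mathcal V$ consist of the 24 words $u^it^j$ and $u^itu^{-1}t^j$, where $0\le i\le3$ and $0\le j\le2$. Clearly $E\prec\mathcal V$.

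**Theorem 3.3.** *Let $W$ be one of $G_4,\dots,G_{15}$, and let $m=|Z(W)|$. There are lifts $v_c\in B$ of the elements $c\in W/Z(W)$, with $v_1=1$, such that*
$$H=\bigoplus_{c\in W/Z(W)}\ \bigoplus_{k=0}^{m-1}R\,z_W^kv_c.$$

*Proof.* Let $X_0\subset X$ be the hyperplane complement of $W_0$, and take $x\in X_0$. The preimage $B'$ of $W$ in $B_0$ is $\pi_1(X_0/W)$. The inclusion induces a surjection $\phi:B'\to B$ with $\phi(z^{24/m})=z_W$.

Let $U\subset H$ be the span of $\phi(\mathcal V_{[0,23]}\cap B')$. We claim that
$$K=(B_0\setminus B')\cup\{g\in B':\phi(g)\in U\}$$
is closed. Write $g\sigma^jg'=\tau^jgg'$, where $\tau=g\sigma g^{-1}$ is a distinguished braided reflection of $B_0$ around some hyperplane $L$. The pointwise stabilizer of $L$ has order $e$ in $W_0$; let $d$ be its order in $W$.

The integers $j$ with $\tau^jgg'\in B'$, if there are any, form one class modulo $e/d$. Any $e$ consecutive integers contain $d$ consecutive members of this class. The braid $\phi(\tau^{e/d})$ is trivial if $d=1$, and otherwise it is a distinguished braided reflection of $B$ around $L$. The claim thus follows from (2).

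By Proposition 3.2, $K$ contains $z^k\mathcal V$ for all $k\ge0$. Hence $z_WU\subset U$. By Theorem 2.3, $H$ is a finitely generated $R$-module, so $z_W^{-1}$ is integral over $R$ and lies in $R[z_W]$. It follows that $K$ contains $z^k\mathcal V$ for all $k\in\mathbb Z$. Proposition 3.2 now gives $K=B_0$, that is, $H=U$.

For $W=W_0$, specializing $H$ to $\mathbb CW_0$ shows that $\mathcal V$ maps onto $W_0/Z(W_0)$. Both sets have 24 elements, so this map is bijective.

In general $Z(W)=W\cap Z(W_0)$, so $W/Z(W)$ is a subgroup of $W_0/Z(W_0)$. If $v\in\mathcal V$ maps to an element $c$ of this subgroup, the integers $k$ with $z^kv\in B'$ form one class modulo $24/m$. Put $v_c=\phi(z^kv)$ for the least such $k\ge0$. For the other $v\in\mathcal V$ there is no such $k$. Thus $U$ is spanned by the $|W|$ elements $z_W^kv_c$ with $0\le k<m$, and Proposition 1.2 completes the proof. ∎

**Remark 3.4.** For $G_{11}$ the module $U$ is exactly Chavli's. For the other groups our $v_c$ are read off from the same 24 words, and they need not coincide with the words chosen group by group in [C].
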